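# The Largest Advantage of Collective Measurements in Quantum State Testing Is Quadratic in the Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A hypothesis about an unknown $d$-dimensional quantum state can be tested by measuring many copies collectively, or by measuring them one at a time with adaptively chosen settings. The largest factor by which collective measurements can reduce the sample size has not been determined, and the known separations do not exceed $d$ up to logarithmic factors. We show that this factor is $d^2$, up to a power of $\log d$. For the upper bound, we construct a single-copy protocol that estimates the acceptance probability of any $n$-copy measurement from $O(d^2n)$ copies. For the lower bound, we consider the detection of a small leakage out of an unknown subspace. This problem is solved by $5d^2$ copies measured collectively, while every adaptive single-copy protocol needs at least $c\,d^4/\log^{10}d$ copies.

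## 1. Introduction

Inference about a quantum state begins with the choice of a measurement. A collective measurement acts on all copies at once and requires a large quantum memory. A single-copy protocol measures each copy on arrival and keeps only a classical record. The two models have been compared for many individual tasks, including tomography, purity testing and the prediction of observables. These comparisons leave open how much a quantum memory can save in the most favorable problem.

One example is central to this paper. A source should emit a state supported on an unknown subspace, and we want to know whether a small amount of probability has leaked out of it. Questions of this type arise when a weak incoherent signal is to be detected above low-rank noise (Gardner et al., 2026). A collective measurement can look for an increase in rank without locating the subspace. A single-copy protocol has to locate it, and the error in doing so resembles leakage.

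### 1.1 Problem Formulation

A testing problem $\mathcal P=(\mathcal S_0,\mathcal S_1)$ is a pair of nonempty sets of density matrices on $\mathbb C^d$, $d\ge2$. Its collective sample size $n_{\rm col}(\mathcal P)$ is the least $n$ for which some operator $0\preceq O\preceq I$ satisfies

$$\operatorname{tr}(O\rho^{\otimes n})\le 1/3\ \text{ on }\mathcal S_0,\qquad \operatorname{tr}(O\rho^{\otimes n})\ge 2/3\ \text{ on }\mathcal S_1 .$$

An adaptive single-copy protocol applies to each copy a positive operator-valued measure (POVM), which may depend on earlier outcomes and on a random seed. Let $n_{\rm sc}(\mathcal P)$ be the least number of copies with which such a protocol errs with probability at most $1/3$ on $\mathcal S_0\cup\mathcal S_1$. We study

$$\mathcal G(d)=\sup\left\{\frac{n_{\rm sc}(\mathcal P)}{n_{\rm col}(\mathcal P)}:\ n_{\rm col}(\mathcal P)<\infty\right\}.$$

Let $r=\lfloor d/2\rfloor$, and let $\lambda_1\ge\dots\ge\lambda_d$ be the eigenvalues of $\rho$. The *leakage problem* $\mathcal P_{\rm leak}$ is

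$$H_0:\ \operatorname{rank}\rho\le r\qquad\text{against}\qquad H_1:\ \lambda_r\ge \frac1d\ \text{ and }\ \sum_{i>r}\lambda_i\ge \frac1{d^2}. \tag{1}$$

### 1.2 Our Results and Contribution

We prove that

$$\frac{c\,d^2}{\log^{10}d}\le \mathcal G(d)\le C d^2 .$$

For a system of $q$ qubits, the largest advantage is thus $4^q$ up to a polynomial in $q$. The exact logarithmic factor remains open. The result has two parts.

1. We give one single-copy protocol that estimates $\operatorname{tr}(O\rho^{\otimes n})$ to accuracy $\alpha$, for any $O$ and $\rho$, from $O(d^2n/\alpha^2)$ copies. There is no logarithmic factor and no condition on the spectrum.
2. We show that $\mathcal P_{\rm leak}$ attains the ratio $d^2$ up to logarithms. To our knowledge, this is the first separation between the two models that is polynomially larger than the dimension. It allows unlimited adaptivity.

### 1.3 Comparison with Existing Literature

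Tomography at constant accuracy takes order $d^2$ copies collectively (O'Donnell and Wright, 2016; Haah et al., 2017) and order $d^3$ copies with adaptive single-copy measurements (Chen et al., 2023). Chen et al. (2021) established the ratio $\sqrt d$ for purity testing and the ratio $d$, up to logarithms, for Pauli observables. Their construction gives $\mathcal G(d)\gtrsim d/\log d$.

In the other direction, adaptive tomography to infidelity $c/n$ (Chen et al., 2023) simulates any $n$-copy test with $d^3n$ copies, up to logarithms in $d$ and $n$. The exponent of $\mathcal G(d)$ was therefore known only to lie between 1 and 3.

The corresponding question in local estimation goes back to Gill and Massar (2000). Das et al. (2025) obtained a precision ratio of $d+1$ for tomography of the maximally mixed state, and conjectured that it is the maximum over local problems. Our result does not contradict their conjecture, which concerns Cramér–Rao bounds at full-rank states. It shows that the linear law fails for composite hypotheses.

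Our collective test is the rank test of O'Donnell and Wright (2021). Without the promise on $\lambda_r$, rank testing at distance $\varepsilon$ needs nearly $r^2/\varepsilon$ copies even collectively (Wang, 2026), so the promise in (1) matters. Akresh et al. (2026) proved a single-copy lower bound of order $\sqrt d$ for every nontrivial unitarily invariant property.

Several ingredients come from earlier work. U-statistics of unbiased single-copy estimators appear in Huang et al. (2020). Pair measurements with repeated changes of basis appear in Flammia and O'Donnell (2024). Posterior anti-concentration was used for adaptive tomography by Chen et al. (2023). The auxiliary Gaussian observation in our lower bound is stochastic localization, in the form given by El Alaoui and Montanari (2022).

### 1.4 Notation

We write $|\cdot|$ for the Euclidean norm, and $\|\cdot\|$ and $\|\cdot\|_F$ for the operator and Frobenius norms. The negative part of a Hermitian matrix $A$ is $A_-$. In a given orthonormal basis $(e_j)$, we set $E_{jk}=e_je_k^\dagger$, and $\operatorname{diag}(\sigma)$ is the diagonal part of $\sigma$. The Laplacian $\Delta$ on $\mathbb C^r$ is taken in the $2r$ real coordinates. The letters $c$ and $C$ denote positive absolute constants whose values may change.

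## 2. Methodology

Section 2.1 describes the obstacle to simulating a collective measurement. Sections 2.2 and 2.3 introduce the two components of the protocol, and Section 2.4 combines them.

### 2.1 Challenges Underlying Single-copy Simulation

A plug-in estimator of $\operatorname{tr}(O\rho^{\otimes n})$ needs infidelity of order $1/n$, which costs $d^3n$ copies. A U-statistic removes the plug-in bias. Its variance, however, depends on the measurement basis, since $O$ may be very sensitive to directions in which $\rho$ is small. We therefore learn a basis that resolves the spectrum down to order $1/n$. The remaining directions are controlled through the bound $\|O\|\le1$.

### 2.2 Pair Measurement: An Unbiased Estimator

Fix a basis and take two copies of a state $\sigma$. Measure the first in the basis, with outcome $J$. Measure the second with the POVM

$$\left\{\frac{(e_j+\omega e_k)(e_j+\omega e_k)^\dagger}{4(d-1)}:\ j<k,\ \omega\in\{\pm1,\pm i\}\right\},$$

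with outcome $(j,k,\omega)$. The *pair estimator* is

$$\widehat\sigma=E_{JJ}+(d-1)(\bar\omega E_{jk}+\omega E_{kj}).$$

### 2.3 Basis Refinement: A Uniform Procedure for All Spectra

Given $\eta\in(0,1/2)$, set $k_*=\lceil\log_2(1/\eta)\rceil$, $\mu_k=2^{-k}$ and $S_0=\frac32I$. For $k=1,\dots,k_*$, form

$$m_k=\lceil Cd(d+k_*-k)/\mu_k\rceil$$

pair estimators in an eigenbasis of $S_{k-1}$. Let $S_k$ be their average plus $\mu_kI$. The output is an eigenbasis of $S_{k_*}$. The procedure uses at most $Cd^2/\eta$ copies.

### 2.4 Estimation of the Acceptance Probability

Let $\eta=\alpha/(2n)$. Replace each copy by $I/d$ independently with probability $\eta$, which produces copies of

$$\sigma=(1-\eta)\rho+\eta I/d .$$

Run the basis refinement on $\sigma$. In the resulting basis, form $m=\lceil Cd^2n/\alpha^2\rceil$ fresh pair estimators and report

$$\widehat P=\frac{(m-n)!}{m!}\sum_{i_1,\dots,i_n\ \text{distinct}}\operatorname{tr}\big[O(\widehat\sigma_{i_1}\otimes\dots\otimes\widehat\sigma_{i_n})\big]. \tag{2}$$

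The measurements do not depend on $O$. We make no claim about the time needed to evaluate (2).

## 3. Theoretical Justification

### 3.1 Properties of the Initial Estimators

The next two propositions are proved in the appendix.

**Proposition 1.** *The pair estimator is unbiased and has trace one. For every complex matrix $F$ and vector $y$,*

$$\mathbb E|\operatorname{tr}F\widehat\sigma|^2\le 4d\operatorname{tr}\big[\operatorname{diag}(\sigma)(FF^\dagger+F^\dagger F)\big],\qquad |y^\dagger\widehat\sigma y|\le d|y|^2 .$$

**Proposition 2.** *With probability at least $19/20$, the basis constructed in Section 2.3 satisfies $\operatorname{diag}(\sigma)\preceq3(\sigma+\eta I)$.*

### 3.2 Universal Simulation and Separation

**Theorem 1.** *Let $n\ge1$ and $\alpha\in(0,1)$. The protocol of Section 2.4 uses at most $Cd^2n/\alpha^2$ copies. For every state $\rho$ and every $0\preceq O\preceq I$,*

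$$\mathbb P\big(|\widehat P-\operatorname{tr}(O\rho^{\otimes n})|\le\alpha\big)\ge 9/10 .$$

**Theorem 2.** *For all sufficiently large $d$,*

$$n_{\rm col}(\mathcal P_{\rm leak})\le5d^2,\qquad n_{\rm sc}(\mathcal P_{\rm leak})\ge c\,d^4/\log^{10}d .$$

**Corollary 1.** *For all $d\ge2$, $\ c\,d^2/\log^{10}d\le\mathcal G(d)\le Cd^2$.*

The upper bound follows by taking $\alpha=1/10$ in Theorem 1 and comparing $\widehat P$ with $1/2$. The lower bound follows from Theorem 2 for large $d$, and from $\mathcal G(d)\ge1$ otherwise.

Two consequences are worth recording. First, medians over repetitions estimate the acceptance probabilities of $M$ different $n$-copy measurements simultaneously, at the cost of a factor $O(\log(2M))$. Second, Theorem 1 solves $\mathcal P_{\rm leak}$ with $O(d^4)$ copies, so the single-copy bound in Theorem 2 is sharp up to logarithms.

### 3.3 Analysis Related to Adaptivity in the Lower Bound

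Consider a protocol that uses $N$ copies, and put $\kappa=r^2/N$. For $X\in\mathbb C^{r\times r}$ and $\theta\ge0$, define a state on the first $2r$ coordinates by

$$\rho(X,\theta)=\frac1Z\begin{pmatrix}I&\sqrt\kappa X^\dagger\\ \sqrt\kappa X&\kappa(XX^\dagger+\theta I)\end{pmatrix},\qquad Z=r+\kappa(\|X\|_F^2+r\theta). \tag{3}$$

It has rank $r$ when $\theta=0$. Give $X$ the Gaussian prior with density proportional to $\exp(-\|X\|_F^2)$. Let $Q_\theta$ be the resulting marginal law of the outcomes, and let $\mathcal I(\theta)$ be its Fisher information for $\theta$.

**Proposition 3.** *Let $r$ be sufficiently large and $N\le r^4$. Every deterministic adaptive protocol with finite rank-one POVMs satisfies*

$$\mathcal I(\theta)\le C\log^{20}r\qquad\text{for all }\theta\in[r^{-3},1].$$

If $X$ were known, the information about $\theta$ could be of order $r$. The proof must therefore use the uncertainty in $X$. We offset an increase in $\theta$ by contracting $X$ toward its posterior mean. The contraction is weighted by the inverse posterior covariance, so that the net change in each unnormalized outcome probability has posterior mean zero. Two further arguments show that this covariance is not too small and that the remaining fluctuations are controlled.

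## 4. Proof

Theorem 1 is proved in Section 4.1, Theorem 2 in Section 4.2, and Proposition 3 in Section 4.3. The auxiliary probability bounds are proved in the appendix.

### 4.1 Proof of Theorem 1

Averaging $O$ over permutations of the copies changes neither (2) nor its target. We may thus assume that $O$ is permutation invariant. For $1\le j\le n$, define $O_j$ by

$$\operatorname{tr}[O_j(A_1\otimes\dots\otimes A_j)]=\operatorname{tr}[O(A_1^\circ\otimes\dots\otimes A_j^\circ\otimes\sigma^{\otimes(n-j)})],\qquad A^\circ=A-(\operatorname{tr}A)\sigma .$$

Introduce the positive semidefinite quadratic forms

$$q_L(F)=\operatorname{tr}(\sigma FF^\dagger),\qquad q_R(F)=\operatorname{tr}(\sigma F^\dagger F),\qquad q_0(F)=2\eta\|F\|_F^2 .$$

**Lemma 1.** *If $a+b=j$, then $(q_L^{\otimes a}\otimes q_R^{\otimes b})(O_j)\le d^{2\min(a,b)}(2j/n)^j$.*

*Proof.* Regard $\Xi=\sigma^{1/2}$ as a unit vector in $\mathbb C^{d\times d}$ with the Frobenius inner product. Left multiplication by $O$ is a contraction on the $n$-th tensor power of this space. Summing over an orthonormal basis that contains $\Xi$,

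$$q_L(F)=\sum_\Psi|\operatorname{tr}(F\Psi\Xi)|^2,\qquad q_R(F)=\sum_\Phi|\operatorname{tr}(F\Xi\Phi^\dagger)|^2 .$$

The map $A\mapsto A^\circ$ sends $\Xi^2$ to zero. It fixes $\Psi\Xi$ and $\Xi\Phi^\dagger$ for the other basis elements. The quantity in the lemma is therefore the squared Frobenius norm of the sesquilinear form

$$T(\Psi,\Phi)=\big\langle\Xi^{\otimes a}\otimes\Phi\otimes\Xi^{\otimes(n-j)},\ O\,(\Psi\otimes\Xi^{\otimes(n-a)})\big\rangle$$

on $(\Xi^\perp)^{\otimes a}\times(\Xi^\perp)^{\otimes b}$. This form has rank at most $d^{2\min(a,b)}$.

To bound its operator norm, choose $j$ disjoint groups of $s=\lfloor n/j\rfloor\ge n/(2j)$ tensor positions. Let $\Psi$ and $\Phi$ be unit vectors. Place the factors of $\Psi$ at one position in each of the first $a$ groups, and put $\Xi$ everywhere else. The $s^a$ placements are orthonormal; let $\widetilde\Psi$ be their sum. Define $\widetilde\Phi$ in the same way from the last $b$ groups.

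Permutation invariance gives $\langle\widetilde\Phi,O\widetilde\Psi\rangle=s^jT(\Psi,\Phi)$, and the left side has modulus at most $s^{j/2}$. Hence $|T(\Psi,\Phi)|^2\le s^{-j}$. Multiplying by the rank proves the lemma. ∎

Condition on a basis that satisfies Proposition 2. By Proposition 1, the form $F\mapsto\mathbb E|\operatorname{tr}F\widehat\sigma|^2$ is at most $12d(q_L+q_R+q_0)$. Since $\operatorname{tr}\widehat\sigma=1$, the $j$-th Hoeffding kernel of (2) is

$$h_j=\operatorname{tr}[O_j(\widehat\sigma_1\otimes\dots\otimes\widehat\sigma_j)].$$

Tensor products preserve inequalities between positive semidefinite forms, so

$$\mathbb Eh_j^2\le(12d)^j(q_L+q_R+q_0)^{\otimes j}(O_j).$$

Expand the right side into $3^j$ terms, and consider one with $a$ factors $q_L$ and $b$ factors $q_R$. Because $\sigma\succeq\eta I/d$, we have both $q_0\le2dq_L$ and $q_0\le2dq_R$. Replace every $q_0$ by the more frequent of the two forms, which leaves $\min(a,b)$ unchanged. By Lemma 1, the term is at most

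$$(2d)^{j-a-b}d^{2\min(a,b)}(2j/n)^j\le(4dj/n)^j .$$

Using $\binom nj\le(en/j)^j$, we obtain $\binom nj\mathbb Eh_j^2\le(400d^2)^j$. The variance formula of Hoeffding (1948) now gives

$$\operatorname{Var}\widehat P=\sum_{j=1}^n\binom nj^2\binom mj^{-1}\mathbb Eh_j^2\le\sum_{j\ge1}\left(\frac{400d^2n}{m}\right)^j\le\frac{\alpha^2}{80},$$

provided that the constant in $m$ is large enough.

The mean of $\widehat P$ is $\operatorname{tr}(O\sigma^{\otimes n})$, which is within $n\eta=\alpha/2$ of the target. Chebyshev's inequality and Proposition 2 bound the total failure probability by $1/10$. ∎

### 4.2 Proof of Theorem 2

**Collective upper bound.** We use the following description of weak Schur sampling (see O'Donnell and Wright, 2021). Applied to $\rho^{\otimes n}$, this measurement returns a Young diagram. Its number of rows is distributed as the length of the longest strictly decreasing subsequence in a word of $n$ independent letters with probabilities $(\lambda_i)$.

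Reject $H_0$ when there are more than $r$ rows. This never happens under $H_0$. Under $H_1$, scan the word for a letter larger than $r$, and then for $r,r-1,\dots,1$ in turn. The expected waiting time is at most $d^2+rd\le3d^2/2$. With $n=5d^2$, Markov's inequality bounds the error by $3/10$.

**Single-copy lower bound.** Every POVM in finite dimension is a mixture of POVMs with finitely many outcomes (Chiribella et al., 2007). Refining the elements to rank one loses no information. After conditioning on the random seed, Proposition 3 therefore applies to any protocol.

Let $\theta_1=c_0\log^{-10}r$ for a small constant $c_0$, and let $N=\lfloor\theta_1r^2d^2/8\rfloor$. For large $d$ we have $10r^3\le N\le r^4$.

The state $\rho(X,\theta)$ is a mixture that gives $\rho(X,0)$ weight at least $1-\kappa\theta$. Thus $\operatorname{TV}(Q_0,Q_{r^{-3}})\le N\kappa r^{-3}=1/r$. By Proposition 3,

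$$\operatorname{TV}(Q_0,Q_{\theta_1})\le\frac1r+\frac12\int_{r^{-3}}^{\theta_1}\sqrt{\mathcal I(\theta)}\,d\theta\le\frac15 . \tag{4}$$

Every $\rho(X,0)$ satisfies $H_0$. We check that $\rho(X,\theta_1)$ satisfies $H_1$ whenever $\|X\|\le3\sqrt r$, an event of probability at least $1-e^{-cr}$.

On this event, $Z\le2r$ and $\sqrt\kappa\|X\|\le1$. Interlacing with the upper left block of (3) gives $\lambda_r\ge1/Z\ge1/d$. Moreover,

$$Z\rho(X,\theta_1)=T\begin{pmatrix}I&0\\0&\kappa\theta_1I\end{pmatrix}T^\dagger,\qquad T=\begin{pmatrix}I&0\\\sqrt\kappa X&I\end{pmatrix},\qquad\|T^{-1}\|\le2 .$$

All $2r$ eigenvalues of this state are therefore at least $\kappa\theta_1/(8r)$. It follows that $\sum_{i>r}\lambda_i\ge\kappa\theta_1/8\ge d^{-2}$.

A successful test with at most $N$ copies would separate $Q_0$ and $Q_{\theta_1}$ by at least $1/3-e^{-cr}$ for some value of the seed. This contradicts (4). ∎

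### 4.3 Proof of Proposition 3

Fix $\theta\in[r^{-3},1]$ and put $L=\log r$. Probabilities refer to the joint law of $X$ and the data at this value of $\theta$. All constants are uniform in $\theta$ and in the protocol.

**The likelihood.** Compress each POVM to the first $2r$ coordinates and discard zero elements. Write its elements as $vv^\dagger$ with $v=(a,b/\sqrt\kappa)$. Completeness gives $\sum bb^\dagger=\kappa I$. The probability of an element is $p/Z$, where

$$p=|a+X^\dagger b|^2+\theta|b|^2 .$$

Let $(a_t,b_t,p_t)$ correspond to the outcome observed in round $t$, and define

$$\Lambda_t=\sum_{i\le t}\frac{b_ib_i^\dagger}{p_i}-\frac{t\kappa}{Z}I .$$

Since $t\kappa/Z\le r$, we always have $\Lambda_t\succeq-rI$.

**An auxiliary observation.** Let $V=(X,XX^\dagger/\sqrt r)$. We regard it as an element of the real Hilbert space of pairs consisting of a complex matrix and a Hermitian matrix, with the Frobenius norm. After the protocol ends, reveal

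$$Y_s=sV+B_s,\qquad 0\le s\le\tau,$$

where $B$ is an independent standard Brownian motion and $\tau\le2$. Write $B'_s$ for its Hermitian component.

Let $\mathcal F_{t,\tau}$ be generated by the first $t$ outcomes and $(Y_s)_{s\le\tau}$, and put $\mathcal F_\tau=\mathcal F_{N,\tau}$. Up to an additive term depending only on the data, the logarithm of the joint density of $X$ and these data is

$$\ell_{t,\tau}(X,\theta)=-\|X\|_F^2+\sum_{i\le t}\log p_i-t\log Z+\langle Y_\tau,V\rangle-\frac\tau2\|V\|_F^2 . \tag{5}$$

Let $\mathcal I_\tau(\theta)$ be the Fisher information for $\theta$ in $\mathcal F_\tau$. Since $\mathcal I(\theta)\le\mathcal I_\tau(\theta)$ for every $\tau$, it suffices to prove

$$\int_1^2\mathcal I_\tau(\theta)\,d\tau\le CL^{20}. \tag{6}$$

Define

$$\begin{aligned}
&\bar V_\tau=\mathbb E[V\mid\mathcal F_\tau]=(M_\tau,W_\tau/\sqrt r),\qquad \Sigma_\tau=W_\tau-M_\tau M_\tau^\dagger,\\
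&U_{t,\tau}=4+2\|(\Lambda_t)_-\|+2\|B'_\tau\|/\sqrt r+\tau(1+4\|X\|^2/r).
\end{aligned}$$

With $\gamma=c_1r/L^3$ for a sufficiently small constant $c_1$, consider the events

$$\begin{aligned}
\mathcal A_1&=\{\|X\|\le3\sqrt r,\ \|B'_\tau\|\le C\sqrt r\},\\
\mathcal A_2&=\{\|\Lambda_N\|\le L^3,\ \ p_t\ge r|b_t|^2/(48L^3)\text{ for all }t\},\\
\mathcal A_3&=\{\|M_\tau\|\le4\sqrt r,\ \Sigma_\tau\succeq\gamma I\}.
\end{aligned}$$

**Lemma 2.** *For every $\tau\in[0,2]$, the event $\mathcal A=\mathcal A_1\cap\mathcal A_2\cap\mathcal A_3$ has probability at least $1-e^{-cL^3}$.*

The proof is given in Appendix A.3. The next lemma converts a change of variables into a bound on the Fisher information.

**Lemma 3.** *Let $A$ and $\widetilde M$ be bounded $\mathcal F_\tau$-measurable matrices, with $A$ Hermitian. Put $\xi=-\frac12A(X-\widetilde M)$ and*

$$\dot p_t=|b_t|^2+2\operatorname{Re}\big[b_t^\dagger\xi(a_t+X^\dagger b_t)\big].$$

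*Then*

$$\mathcal I_\tau(\theta)\le\mathbb E\Big[\sum_{t\le N}\frac{\dot p_t^2}{p_t^2}+U_{N,\tau}\|\xi\|_F^2+\frac r2\|A\|_F^2\Big].$$

*Proof.* Fix the data, write $\ell=\ell_{N,\tau}$, and put $\varphi(\theta)=\log\int e^{\ell(X,\theta)}dX$. The first two $\theta$-derivatives of $\ell$ are bounded near any positive $\theta$. Hence $\mathcal I_\tau(\theta)=-\mathbb E\varphi''(\theta)$.

For small $h$, the affine map $X\mapsto X+h\xi(X)$ has real Jacobian $\det(I-hA/2)^{2r}$. Changing variables and applying Jensen's inequality,

$$\varphi(\theta+h)-\varphi(\theta)\ge\mathbb E[\ell(X+h\xi,\theta+h)-\ell(X,\theta)\mid\mathcal F_\tau]+2r\log\det(I-hA/2).$$

This holds for $h$ of either sign, with equality at $h=0$. Let dots denote derivatives in $h$ at zero. Then

$$\varphi''(\theta)\ge\mathbb E[\ddot\ell\mid\mathcal F_\tau]-\frac r2\|A\|_F^2 .$$

Differentiation under the expectation is valid because the derivatives grow polynomially in $X$ and the posterior has Gaussian tails.

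We have $\ddot p_t=2|\xi^\dagger b_t|^2$, $\ddot Z=2\kappa\|\xi\|_F^2$ and $\ddot V=(0,2\xi\xi^\dagger/\sqrt r)$. Substitution in (5) gives

$$\ddot\ell=-2\|\xi\|_F^2-\sum_t\frac{\dot p_t^2}{p_t^2}+N\frac{\dot Z^2}{Z^2}+2\operatorname{tr}\Big[\xi^\dagger\Big(\Lambda_N+\frac{B'_\tau}{\sqrt r}\Big)\xi\Big]-\tau\|\dot V\|_F^2 .$$

Since $\|\dot V\|_F^2\le(1+4\|X\|^2/r)\|\xi\|_F^2$, the lemma follows. ∎

**Choice of the contraction.** Let $\widetilde M_\tau$ be the Frobenius projection of $M_\tau$ onto $\{M:\|M\|\le4\sqrt r\}$. With $f(x)=1/\max(x,\gamma)$, set

$$A_\tau=f(W_\tau-\widetilde M_\tau\widetilde M_\tau^\dagger),\qquad G_\tau=A_\tau\widetilde M_\tau/\sqrt r,\qquad\Theta_\tau=(A_\tau,G_\tau).$$

Then $\|A_\tau\|\le1/\gamma$. The projection is 1-Lipschitz. The function $f$ is $\gamma^{-2}$-Lipschitz, and the same constant holds for its action on Hermitian matrices in Frobenius norm. Also, $W_\tau-\widetilde M_\tau\widetilde M_\tau^\dagger$ is a $9\sqrt r$-Lipschitz function of $\bar V_\tau$. Consequently,

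$$r\|\Theta_\tau\|_F^2\le CL^6,\qquad r\|\Theta_\tau-\Theta_s\|_F^2\le\frac{CL^{12}}{r^2}\|\bar V_\tau-\bar V_s\|_F^2 . \tag{7}$$

Apply Lemma 3 with $A_\tau$ and $\widetilde M_\tau$. On $\mathcal A$, we have $U_{N,\tau}\le CL^3$ and $\|\xi\|_F^2\le CL^6$. Everywhere,

$$|\dot p_t|/p_t\le\theta^{-1}+2\|\xi\|\theta^{-1/2}.$$

Thus the integrand in Lemma 3 has second moment bounded by a fixed power of $r$. By Lemma 2 and Cauchy–Schwarz, the complement of $\mathcal A$ contributes $o(1)$. We obtain

$$\mathcal I_\tau(\theta)\le CL^9+\mathbb E\Big[\mathbf 1_{\mathcal A}\sum_t\dot p_t^2/p_t^2\Big]. \tag{8}$$

**Cancellation of the constant term.** On $\mathcal A_3$, we have $\widetilde M_\tau=M_\tau$ and $A_\tau\Sigma_\tau=I$. Write $V-\bar V_\tau=(v_1,v_2)$. Then

$$(X-M_\tau)X^\dagger=\Sigma_\tau+\sqrt r\,v_2-M_\tau v_1^\dagger .$$

The term $\Sigma_\tau$ cancels $|b_t|^2$ in $\dot p_t$. Hence $\dot p_t=-R_t(\Theta_\tau;V-\bar V_\tau)$, where

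$$R_t\big((A,G);(v_1,v_2)\big)=\operatorname{Re}\big[b_t^\dagger Av_1a_t+\sqrt r\,b_t^\dagger Av_2b_t-\sqrt r\,b_t^\dagger Gv_1^\dagger b_t\big].$$

This expression is real-linear in each of its two arguments. Put $w_t=|a_t|^2+r|b_t|^2$. As a functional of $(v_1,v_2)$, $R_t$ has squared norm at most $2w_t(|A^\dagger b_t|^2+|G^\dagger b_t|^2)$.

On $\mathcal A_1\cap\mathcal A_2$, we have $p_t\le19w_t$, $w_t\le CL^3p_t$, and $\sum_tb_tb_t^\dagger/p_t\preceq2rI$. In particular, this event is contained in the $\mathcal F_0$-measurable event

$$\mathcal E=\Big\{\sum_tb_tb_t^\dagger/w_t\preceq38rI\Big\}.$$

Define the linear map $\mathcal R_\Theta v=\mathbf 1_{\mathcal E}\,(R_t(\Theta;v)/w_t)_{t\le N}$. The preceding bounds give

$$\|\mathcal R_\Theta\|_F^2\le76r\|\Theta\|_F^2,\qquad \mathbf 1_{\mathcal A}\sum_t\frac{\dot p_t^2}{p_t^2}\le CL^6\,|\mathcal R_{\Theta_\tau}(V-\bar V_\tau)|^2 . \tag{9}$$

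In view of (8) and (9), the following lemma proves (6).

**Lemma 4.** $\displaystyle\int_1^2\mathbb E|\mathcal R_{\Theta_\tau}(V-\bar V_\tau)|^2\,d\tau\le CL^{14}$.

*Proof.* Let $s<\tau$, and let $\mathcal R$ be an $\mathcal F_s$-measurable linear map. The conditional mean $\mathcal R\bar V_\tau$ predicts $\mathcal RV$ at least as well as $\mathcal R(Y_\tau-Y_s)/(\tau-s)$. The latter has an independent Gaussian error, so

$$\mathbb E|\mathcal R(V-\bar V_\tau)|^2\le\frac{\mathbb E\|\mathcal R\|_F^2}{\tau-s}. \tag{10}$$

Next, $\bar V_\tau$ is a martingale and $\mathbb E\|V-\mathbb EV\|_F^2=2r^2$. Thus $\tau\mapsto\mathbb E\|\bar V_\tau\|_F^2$ is nondecreasing, with total increase at most $2r^2$. For $0\le h'<h\le1$, it follows that

$$\int_1^2\mathbb E\|\bar V_{\tau-h'}-\bar V_{\tau-h}\|_F^2\,d\tau\le2r^2(h-h'). \tag{11}$$

Put $\tau_k=\tau-2^{-k}$ and decompose

$$\Theta_\tau=\Theta_{\tau_0}+\sum_{k=1}^J(\Theta_{\tau_k}-\Theta_{\tau_{k-1}})+(\Theta_\tau-\Theta_{\tau_J}).$$

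We bound the integral in the lemma with each piece in place of $\Theta_\tau$.

- By (7), (9) and (10), the first piece contributes at most $CL^6$.
- The $k$-th difference is $\mathcal F_{\tau_k}$-measurable. By (7) and (9)–(11), it contributes at most $2^k\cdot CL^{12}r^{-2}\cdot2r^22^{-k}\le CL^{12}$.
- For the last piece, use Cauchy–Schwarz, the bound $\mathbb E\|V-\bar V_\tau\|_F^4\le Cr^4$, both parts of (7), and (11). Its contribution is at most $Cr^2L^92^{-J/2}$, which is at most one for $J=\lceil CL\rceil$.

The map $\Theta\mapsto\mathcal R_\Theta$ is linear. The triangle inequality in $L^2$ therefore bounds the total by $C(J+2)^2L^{12}\le CL^{14}$. ∎

This completes the proof of Proposition 3.

## Appendix A. Additional Proofs

### A.1 Proofs of Propositions 1 and 2

**Proposition 1.** The outcome $(j,k,\omega)$ has probability

$$\frac{\sigma_{jj}+\sigma_{kk}+\omega\sigma_{jk}+\bar\omega\sigma_{kj}}{4(d-1)}.$$

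Multiplying by $\bar\omega$ and summing over $\omega$ gives $\sigma_{jk}/(d-1)$, which proves unbiasedness. The trace is one by construction. The pair $(j,k)$ has probability $(\sigma_{jj}+\sigma_{kk})/(d-1)$, so

$$\mathbb E|\operatorname{tr}F\widehat\sigma|^2\le2\sum_j\sigma_{jj}|F_{jj}|^2+4(d-1)\sum_{j\ne k}(\sigma_{jj}+\sigma_{kk})|F_{jk}|^2 .$$

This implies the second-moment bound. The last claim follows from $2|y_jy_k|\le|y|^2$. ∎

**Proposition 2.** Put $R_k=\sigma+\mu_kI$. We show by induction that $\frac12R_k\preceq S_k\preceq\frac32R_k$. This holds for $k=0$. If it holds for $k-1$, then in an eigenbasis of $S_{k-1}$,

$$\operatorname{diag}(\sigma)\preceq2S_{k-1}\preceq3R_{k-1}\preceq6R_k . \tag{12}$$

For a unit vector $x$, take $y=R_k^{-1/2}x$. By Proposition 1, $y^\dagger\widehat\sigma y$ is bounded by $d/\mu_k$ and has second moment at most $48d/\mu_k$.

Apply Bernstein's inequality on a $1/4$-net of the unit sphere with at most $9^{2d}$ points. This gives

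$$\mathbb P\Big(\|R_k^{-1/2}(S_k-R_k)R_k^{-1/2}\|>\tfrac12\Big)\le2\cdot9^{2d}e^{-cm_k\mu_k/d}\le\frac{2^{k-k_*}}{40}.$$

The failure probabilities sum to at most $1/20$. Applying the first two inequalities in (12) to $S_{k_*}$ finishes the proof. ∎

### A.2 Posterior Anti-concentration

**Lemma 5.** *Let $r\ge6$, and let $z\in\mathbb C^r$ have a smooth density $e^g$ with Gaussian tails. Suppose that the first two derivatives of $g$ grow at most polynomially, and that $\Delta g\ge-2rU$ for a function $U\ge0$. Then, for $K\ge1$,*

$$\mathbb P\big(|z|^2\le r/(8K)\big)\le2^{-r}+\mathbb E(U-K)_+ .$$

*Proof.* Let $R^2=r/(8K)$ and $\psi=\min\{1,(R/|z|)^{(r-1)/2}\}$. Hardy's inequality in $\mathbb R^{2r}$, followed by integration by parts, gives

$$(r-1)^2\,\mathbb E\frac{\psi^2}{|z|^2}\le\int|\nabla(\psi e^{g/2})|^2=\mathbb E|\nabla\psi|^2-\tfrac12\mathbb E\psi^2\Delta g-\tfrac14\mathbb E\psi^2|\nabla g|^2 .$$

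We have $|\nabla\psi|^2\le(r-1)^2\psi^2/(4|z|^2)$ and $\frac34(r-1)^2\ge r^2/2$. Therefore

$$\mathbb E\Big[\psi^2\Big(\frac r{2|z|^2}-K\Big)\Big]\le\mathbb E(U-K)_+ .$$

The integrand on the left is at least $3K$ for $|z|\le R$, nonnegative for $R<|z|\le2R$, and at least $-2^{1-r}K$ elsewhere. Dividing by $3K$ proves the claim. ∎

**Lemma 6.** *Let $a$ and $b\ne0$ be $\mathcal F_{t,\tau}$-measurable vectors. For $K\ge1$,*

$$\mathbb P\Big(|a+X^\dagger b|^2\le\frac{r|b|^2}{8K}\ \Big|\ \mathcal F_{t,\tau}\Big)\le2^{-r}+\mathbb E\big[(U_{t,\tau}-K)_+\mid\mathcal F_{t,\tau}\big].$$

*Proof.* By scaling, assume $|b|=1$. Write $X=X_\perp+bx^\dagger$ with $x=X^\dagger b$, and condition also on $X_\perp$. We compute the Laplacian of (5) in $x$.

Put $\beta_i=b^\dagger b_i$. Then $\Delta p_i=4r|\beta_i|^2$ and $|\nabla p_i|^2\le4|\beta_i|^2p_i$. Hence

$$\Delta\log p_i\ge4(r-1)|\beta_i|^2/p_i .$$

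Also, $\Delta\log Z\le4r\kappa/Z$. Using $t\kappa/Z\le r$, the first three terms of (5) have Laplacian at least

$$-4r+4(r-1)\,b^\dagger\Lambda_tb-4t\kappa/Z\ge-8r-4r\|(\Lambda_t)_-\| .$$

For the last two terms, $\Delta V=(0,4\sqrt r\,bb^\dagger)$. Each of the $2r$ partial derivatives of $V$ has squared norm at most $1+4\|X\|^2/r$. These terms thus contribute at least

$$-4\sqrt r\,\|B'_\tau\|-2r\tau(1+4\|X\|^2/r).$$

The total is at least $-2rU_{t,\tau}$. Since $\theta>0$, the regularity conditions of Lemma 5 hold. Apply that lemma to $z=a+x$ and average over $X_\perp$. ∎

### A.3 Proof of Lemma 2

Standard Gaussian matrix bounds give $\mathbb P(\mathcal A_1^c)\le e^{-cr}$.

**The event $\mathcal A_2$.** Define $\delta(K)=\max_t\mathbb P(\Lambda_t\not\succeq-KI)$, so that $\delta(r)=0$. Fix $K\in[L^3,r]$. Call a POVM element *dark* if $p<r|b|^2/(48K)$.

We have $U_{t,0}\le2r+4$ always, and $U_{t,0}\le6K$ when $\Lambda_t\succeq-KI$. Consequently,

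$$\mathbb E(U_{t,0}-6K)_+\le2r\delta(K).$$

Let $\zeta$ be the sum of $|b|^2$ over all dark elements of all $N$ POVMs, whether observed or not. Within each round, the values $|b|^2$ sum to $\kappa r$. Lemma 6, applied with $6K$ in place of $K$, gives

$$\mathbb E\zeta\le r^3\{2^{-r}+2r\delta(K)\}.$$

A dark element has probability $p/Z\le|b|^2$. The probability of observing any dark element is therefore at most $\mathbb E\zeta$. The probability that $\zeta>1$ obeys the same bound.

Let $H_t=b_tb_t^\dagger/p_t$ if the observed element is not dark, and let $H_t=0$ otherwise. Then $0\preceq H_t\preceq(48K/r)I$. Given $X$ and the past, its mean is

$$Z^{-1}\Big(\kappa I-\sum_{\rm dark}bb^\dagger\Big).$$

The centered partial sums of the $H_t$ thus form a martingale with increments of norm at most $48K/r$ and predictable quadratic variation at most $48K\cdot I$.

We use the matrix Freedman inequality (Tropp, 2011). Consider an $r\times r$ Hermitian martingale that starts at zero, has increments of norm at most $R$, and has predictable quadratic variation at most $vI$. Its norm ever reaches $u$ with probability at most

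$$2r\exp\{-u^2/(2v+2Ru/3)\}.$$

For $u=K/4$, this is at most $2re^{-cK}$. Combining the three bounds, outside an event of probability $4r^4\delta(K)+e^{-cL^3}$ we have

$$\text{no observed element is dark},\qquad\max_t\|\Lambda_t\|\le K/4+1\le K/2 . \tag{13}$$

In particular,

$$\delta(K/2)\le4r^4\delta(K)+e^{-cL^3}.$$

Start at $K=r$ and halve $K$ until it falls below $L^3$. This takes at most $\log_2r$ steps, so

$$\delta(L^3)\le e^{CL^2}e^{-cL^3}\le e^{-cL^3/2}$$

for large $r$. One more application of (13), with $K=L^3$, gives $\mathbb P(\mathcal A_2^c)\le e^{-cL^3}$ after decreasing $c$.

**The event $\mathcal A_3$.** Jensen's inequality gives

$$\mathbb E(\|M_\tau\|-3\sqrt r)_+\le\mathbb E(\|X\|-3\sqrt r)_+\le e^{-cr},$$

which handles the first condition.

On $\mathcal A_1\cap\mathcal A_2$ we have $U_{N,\tau}\le C_1L^3$, and its second moment is at most $Cr^2$. Hence $\mathbb E(U_{N,\tau}-C_1L^3)_+\le e^{-cL^3}$. Choose $c_1=1/(16C_1)$.

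Let $b$ be a unit eigenvector for the smallest eigenvalue of $\Sigma_\tau$, and put $a=-M_\tau^\dagger b$. Then

$$\mathbb E\big[|a+X^\dagger b|^2\mid\mathcal F_\tau\big]=\lambda_{\min}(\Sigma_\tau).$$

If this is less than $\gamma$, Markov's inequality gives $|a+X^\dagger b|^2\le2\gamma$ with conditional probability at least $1/2$. Lemma 6 with $K=C_1L^3$ now yields

$$\mathbb P\big(\lambda_{\min}(\Sigma_\tau)<\gamma\big)\le2\big(2^{-r}+e^{-cL^3}\big).$$

A union bound over the three events completes the proof. ∎
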